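\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{B.\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\obs}{\mu^{\mathrm{o}}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{center}
{\Large\textsc{Asymptotic Bias and Inference\\ in Large Matching Markets without Transfers}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}\small
\textsc{Abstract.} This paper develops the distribution theory for the Dagsvik--Menzel model when one large stable matching is observed. Under logit tastes, we show that the deferred acceptance outcome is close in total variation to an explicit exponential family. Estimators of the joint surplus are therefore root-$n$ asymptotically normal, whichever stable matching is selected. Their limit law has a nonzero mean, however, which depends on how the surplus is split between the two sides. We prove that no procedure can remove this bias when the split is unknown, and we construct confidence intervals that are valid given a bound on the split. Under normal tastes, the bias is of order $1/\log n$.

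\medskip
\noindent Key words: stable matching, non-transferable utility, central limit theorem, asymptotic bias, monomer--dimer model
\end{quote}

\section{Introduction}

The model of \citet{dagsvik} and \citet{menzel} is a standard framework for estimating preferences from observed matches when utility is not transferable. Agents have random utilities over all potential partners, and the data form a stable matching. As the market grows, the matching frequencies converge to a logit formula, which identifies the sum of the two partners' systematic utilities. Inference has proceeded as if the data were a random sample from this limit. Administrative records, however, often cover the whole market \citep{schwartz}. The relevant uncertainty then lies in the distance between the finite market and its limit, and every outcome depends on the tastes of all agents. In this paper, we derive the limit distribution for that setting.

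Consider a set $\mathcal V$ of women and men whose size is of order $n$, and let $\mathcal E$ be the set of woman--man pairs. Agent $v$ obtains
\begin{equation}\label{eq:utility}
U_{vu}+\sigma\eta_{vu}\ \text{ from partner $u$},\qquad \sigma\max_{1\le l\le J}\eta_{v0l}\ \text{ from staying single},
\end{equation}
where the shocks $\eta$ are i.i.d.\ and $J=\sqrt n$.\footnote{We index markets by the integer $J$ and put $n=J^2$. Rounding $\sqrt n$ instead amounts to adding a known constant to the surplus.} A matching is stable if nobody prefers being single to his or her partner, and no woman and man prefer each other to their outcomes. For $e=uv\in\mathcal E$, the joint surplus is $W_e\equiv U_{uv}+U_{vu}$. With $\lambda_e\equiv\exp(W_e)/n$, the large-market approximation says that $v$ is single with probability $\xi_v$ and that $e$ is matched with probability $m_e$, where
\begin{equation}\label{eq:fixed}
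\xi_v\Big(1+\sum_u\lambda_{uv}\xi_u\Big)=1,\qquad m_{uv}\equiv\lambda_{uv}\xi_u\xi_v .
\end{equation}
Estimators fit these probabilities to the data. This leaves two questions: (1) Do such estimators have a limit distribution, despite the dependence and the multiplicity of stable matchings? (2) Is the approximation error in \eqref{eq:fixed} negligible relative to their standard errors? To our knowledge, both have remained open, even for logit tastes.

For logit tastes, the answer is yes to the first question and no to the second. We show that the entire deferred acceptance matching is asymptotically indistinguishable from a draw from an exponential family. Its natural parameter is not the surplus itself but
\begin{equation}\label{eq:effective}
W_e-\frac{c_e}{\sqrt n},\qquad c_{uv}\equiv\exp(U_{uv})\xi_u+\exp(U_{vu})\xi_v .
\end{equation}
This yields a central limit theorem with closed-form mean and variance under any equilibrium selection. The bias has the same order as the standard error, and it involves $U_{uv}$ and $U_{vu}$ separately. A change of order $n^{-1/2}$ in the surplus can thus be offset by a change in how it is split. Unless the split is known, no analytical or bootstrap correction can center the estimator. Valid intervals remain available if the split is bounded by a known constant.

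The limit \eqref{eq:fixed} also applies to other taste distributions in the Gumbel domain of attraction. We examine the leading case of normal shocks, and find an explicit bias of order $1/\log n$. The robustness of the logit formula to the taste distribution therefore does not extend to inference.

Our proofs do not follow the steps of the matching algorithm. We treat the agents' equilibrium utilities as latent variables and study their posterior given that a matching is stable. Adding one couple multiplies the probability of stability by a posterior mean, which can be evaluated accurately from \eqref{eq:fixed}. The selection among stable matchings enters through a determinant that is nearly constant.

\subsection{Related Literature}

The closest work is \citet{menzel}, who proves the law of large numbers behind \eqref{eq:fixed} and uses the contraction property of that system, as we do. \citet{peski} and \citet{ederer} obtain related limits for roommate and many-to-one markets. \citet{goyal} study the finite-market bias by simulation and apply a bootstrap correction. \citet{schwartz} pose the problem of inference from all outcomes of one finite market, and prove concentration inequalities when preferences on one side are strongly correlated. \citet{diamond} derive asymptotics under homogeneous preferences on both sides. These results do not provide a limit law when both sides have idiosyncratic tastes.

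Our starting point is the integral formula of \citet{knuth} for the probability that a matching is stable, which was developed by \citet{pittel92,pittel24} for uniform preferences. We combine it with the rotations of \citet{irving} and inclusion--exclusion; see \citet{mauras} for a related use of these tools. The exponential family is the monomer--dimer model of \citet{heilmann}, and the recursive coupling that we use for it is of the kind found in \citet{chengu}. The rate $1/\log n$ is familiar from normal extremes \citep{hall}. Our intervals use the fixed-length construction of \citet{donoho} and \citet{armstrong}.

\subsection{Organization}

Section \ref{sec:main} states the assumptions and the results for logit tastes. Section \ref{sec:probit} treats normal tastes, and Section \ref{sec:example} works out an example. Section \ref{sec:conclusion} concludes. Appendix A proves the main results, using lemmas that are proved in Appendix B.

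\subsection{Notations}

A matching $\mu$ is a set of disjoint pairs in $\mathcal E$. We write $\mu_e$ for the indicator of $e\in\mu$ and $\mu(v)$ for the partner of $v$. If both members of $e$ are single, $\mu+e$ is the matching with $e$ added. Sums such as $\sum_u\lambda_{uv}$ run over the side opposite to $v$. The letters $i$ and $j$ denote a woman and a man. The man-optimal stable matching of \citet{gale} is $\mu^M$. For bounded sequences $b_n$ and $V_n$, we write $Z_n\approx\mathbb N(b_n,V_n)$ if $Z_n\Rightarrow\mathbb N(b,V)$ along every subsequence on which $(b_n,V_n)\to(b,V)$. The constant $C$ and the constants in $O(\cdot)$ depend only on the assumed bounds.

\section{Main Theoretical Results}\label{sec:main}

\subsection{Assumptions and Discussions}

We condition on the agents' observed characteristics, so that the systematic utilities form a deterministic array. All quantities except the constant $K$ may vary with $n$.

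\begin{assumption}[Market]\label{a:market}
Utilities follow \eqref{eq:utility}, with i.i.d.\ shocks drawn from a distribution $G$. We have $|\mathcal V|\le Kn$ and $|U_{vu}|\le K$. The observed matching $\obs$ is stable.
\end{assumption}

\begin{assumption}[Logit Tastes]\label{a:logit}
$G(z)=\exp(-e^{-z})$ and $\sigma=1$.
\end{assumption}

\begin{assumption}[Surplus]\label{a:surplus}
$W_e=h_e^\top\theta_0$ for observed vectors $h_e\in\mathbb R^d$, with $d$ fixed, $\|h_e\|\le K$ and $\|\theta_0\|\le K$. The smallest eigenvalue of $n^{-2}\sum_eh_eh_e^\top$ is at least $1/K$.
\end{assumption}

Assumption \ref{a:market} allows discrete or continuous characteristics and requires no smoothness. The rule that selects $\obs$ among the stable matchings is arbitrary and may depend on all the shocks. Assumption \ref{a:surplus} is needed only for estimation. It does not restrict the \emph{split} $s_{ij}\equiv(U_{ij}-U_{ji})/2$.

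The system \eqref{eq:fixed} has a unique positive solution (Lemma \ref{l:fixed}). Our limits are expressed through a weighted fixed-effects regression. Given an array $k=(k_e)$, let $\nu(k)\in\mathbb R^{\mathcal V}$ minimize
\[
\sum_{uv\in\mathcal E}m_{uv}(k_{uv}-\nu_u-\nu_v)^2+\sum_v\xi_v\nu_v^2,
\]
and let $\bar k_{uv}\equiv k_{uv}-\nu_u(k)-\nu_v(k)$ be the residual. Vector arrays are treated coordinatewise. Define the inner product
\begin{equation}\label{eq:inner}
\langle k,g\rangle\equiv\frac1n\sum_em_e\bar k_e\bar g_e^\top+\frac1n\sum_v\xi_v\nu_v(k)\nu_v(g)^\top .
\end{equation}
The normal equations $\sum_um_{uv}\bar k_{uv}=\xi_v\nu_v(k)$ show that
\[
\langle k,g\rangle=\frac1n\sum_em_e\bar k_eg_e^\top=\frac1n\sum_em_ek_e\bar g_e^\top .
\]

\subsection{Large Sample Behavior of Stable Matchings}

For positive weights $\lambda$, the monomer--dimer law on matchings is $\pi_\lambda(\mu)\propto\prod_{e\in\mu}\lambda_e$. Let $\lambda^*_e\equiv\lambda_e\exp(-c_e/\sqrt n)$, with $c_e$ as in \eqref{eq:effective}.

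\begin{theorem}[Law of the Matching]\label{t:tv}
Suppose Assumptions \ref{a:market} and \ref{a:logit} hold. Then
\begin{equation}\label{eq:tv}
\sum_\mu\big|P(\mu^M=\mu)-\pi_{\lambda^*}(\mu)\big|\le\frac{C(\log n)^8}{\sqrt n}.
\end{equation}
Moreover, the number of stable matchings is $O_P(1)$, and the expected number of women whose outcome is not the same in all of them is at most $C(\log n)^8$.
\end{theorem}

By symmetry, \eqref{eq:tv} also holds for the woman-optimal matching. The second assertion contrasts with markets without outside options, where the number of stable matchings diverges \citep{pittel92}. It makes the selection rule irrelevant for averages.

\begin{corollary}\label{c:clt}
Under the assumptions of Theorem \ref{t:tv}, for every uniformly bounded array $k$ of vectors of fixed dimension,
\[
\frac1{\sqrt n}\sum_ek_e(\obs_e-m_e)\approx\mathbb N\big(-\langle k,c\rangle,\ \langle k,k\rangle\big).
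\]
\end{corollary}

We turn to estimation. Let $\xi_v(\theta)$ and $m_e(\theta)$ solve \eqref{eq:fixed} for the surplus $h_e^\top\theta$, and consider estimating equations of the form
\begin{equation}\label{eq:ee}
\sum_ek_e(\theta)\{\obs_e-m_e(\theta)\}=0 .
\end{equation}
The choice $k=h$ defines the moment-matching estimator $\widehat\theta_n$. The pseudo-likelihood that multiplies the probabilities \eqref{eq:fixed} of all agents' outcomes has a score of this form, with $k=h+\bar h$. Put $I_n\equiv\langle h,h\rangle$. Quantities without an argument are evaluated at $\theta_0$.

\begin{theorem}[Asymptotic Normality]\label{t:normal}
Suppose Assumptions \ref{a:market} to \ref{a:surplus} hold. Then $\widehat\theta_n$ exists and is unique with probability approaching one, and
\begin{equation}\label{eq:normal}
\sqrt n(\widehat\theta_n-\theta_0)\approx\mathbb N\big(-I_n^{-1}\langle h,c\rangle,\ I_n^{-1}\big).
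\end{equation}
More generally, let $k_e(\theta)\in\mathbb R^d$ and its first two derivatives be uniformly bounded near $\theta_0$, and let $\Gamma_n\equiv\langle k,h\rangle$ have a bounded inverse. Then any consistent root $\widetilde\theta_n$ of \eqref{eq:ee} satisfies
\[
\sqrt n(\widetilde\theta_n-\theta_0)\approx\mathbb N\big(-\Gamma_n^{-1}\langle k,c\rangle,\ \Gamma_n^{-1}\langle k,k\rangle\Gamma_n^{-\top}\big),
\]
and this covariance matrix is at least $I_n^{-1}$.
\end{theorem}

With finitely many types and one parameter for each pair of types, the mean in \eqref{eq:normal} is simply $-c$. Every surplus is then underestimated. Since $c$ is generally not additive across the two sides, measures of assortative matching are affected as well.

\subsection{Validity of Inference}

The variance in \eqref{eq:normal} can be estimated by plugging in $\widehat\theta_n$. The bias cannot, because $c_{ij}=c_{ij}(\theta_0,s_{ij})$, where
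\[
c_{ij}(\theta,s)\equiv\exp(h_{ij}^\top\theta/2)\{e^{s}\xi_i(\theta)+e^{-s}\xi_j(\theta)\}.
\]
The next result shows that other features of the data do not help.

\begin{theorem}[Impossibility of Bias Correction]\label{t:impossible}
Let $|\mathcal V|\le Kn$, and let $h$ and $\theta_0$ satisfy the bounds in Assumption \ref{a:surplus}. There is $\rho>0$, depending only on $K$, with the following property. For any $\kappa>0$ and any $t$ with $0<\|t\|\le\rho(\cosh\kappa-1)$, there are two sequences of logit markets, with parameters $\theta_0$ and $\theta_0+t/\sqrt n$ and with splits in $[-\kappa,\kappa]$, such that the total variation distance between their laws of $\mu^M$ tends to zero. Consequently, if $\obs=\mu^M$:
\begin{enumerate}
\item[(i)] No estimator, randomized or not, has a root-$n$ limit law with mean zero around the true parameter along both sequences.
\item[(ii)] For any vector $\ell$, an interval for $\ell^\top\theta$ with asymptotic coverage at least $1-\alpha$ along both sequences has length at least $|\ell^\top t|/\sqrt n$ with probability at least $1-2\alpha-o(1)$.
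\end{enumerate}
\end{theorem}

Some restriction on the split is thus necessary. Suppose that $|s_e|\le\kappa$ for a known $\kappa$, and let $c_e^-(\theta)$ and $c_e^+(\theta)$ be the minimum and maximum of $c_e(\theta,s)$ over $|s|\le\kappa$. For a unit vector $\ell$, define
\[
\omega_e\equiv\frac{m_e}{n}\,\ell^\top I_n^{-1}\bar h_e,\qquad
b\equiv\sum_e\omega_e\frac{c_e^++c_e^-}{2},\qquad
B\equiv\sum_e|\omega_e|\frac{c_e^+-c_e^-}{2}.
\]
Let $q$ be the $1-\alpha$ quantile of $|\mathbb N(B,\ell^\top I_n^{-1}\ell)|$. Evaluating $b$ and $q$ at $\widehat\theta_n$ gives the interval
\[
\mathcal C_n(\alpha)\equiv\Big[\ell^\top\widehat\theta_n+\frac{\widehat b-\widehat q}{\sqrt n},\ \ \ell^\top\widehat\theta_n+\frac{\widehat b+\widehat q}{\sqrt n}\Big].
\]

\begin{theorem}[Coverage]\label{t:coverage}
Suppose Assumptions \ref{a:market} to \ref{a:surplus} hold and $|s_e|\le\kappa$ for all $e$. Then $\liminf_nP\{\ell^\top\theta_0\in\mathcal C_n(\alpha)\}\ge1-\alpha$. For some sequence of such splits, the coverage tends to $1-\alpha$.
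\end{theorem}

The length of $\mathcal C_n(\alpha)$ is at most of order $e^\kappa/\sqrt n$. For $\alpha<1/2$, Theorem \ref{t:impossible}(ii) shows that this growth in $\kappa$ cannot be improved.

\begin{remark}
If the split is known, for instance because utilities are assumed symmetric, one can set $c_e^\pm(\theta)=c_e(\theta,s_e)$. Then $B=0$, and the same proof shows that the bias-corrected Wald interval has asymptotically exact coverage.
\end{remark}

\section{The Probit Model}\label{sec:probit}

Normal shocks are common in Bayesian studies of matching \citep{logan,sorensen}. With the scale normalization of \citet{menzel}, they lead to the same limit \eqref{eq:fixed}. Let $\Phi$ and $\phi$ be the standard normal distribution function and density.

\begin{assumption}[Normal Tastes]\label{a:probit}
$G=\Phi$ and $\sigma=J\phi(z_n)$, where $\Phi(z_n)=1-1/J$.
\end{assumption}

With $\gamma$ denoting Euler's constant, the counterpart of $c_e$ is
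\begin{equation}\label{eq:cN}
c^N_{uv}\equiv U_{uv}(1-\gamma+\log\xi_u)+U_{vu}(1-\gamma+\log\xi_v)+\tfrac12(U_{uv}^2+U_{vu}^2).
\end{equation}

\begin{theorem}[Logarithmic Rate]\label{t:probit}
Suppose Assumptions \ref{a:market} and \ref{a:probit} hold. For every uniformly bounded array $k$,
\[
\frac{\log n}{n}\sum_ek_e(\obs_e-m_e)=-\langle k,c^N\rangle+O_P\big((\log n)^{-1/2}\big).
\]
If Assumption \ref{a:surplus} also holds, then
\[
(\log n)(\widehat\theta_n-\theta_0)=-I_n^{-1}\langle h,c^N\rangle+O_P\big((\log n)^{-1/2}\big).
\]
\end{theorem}

Whenever $\ell^\top I_n^{-1}\langle h,c^N\rangle$ is bounded away from zero, the exact rate of $\ell^\top\widehat\theta_n$ is $1/\log n$. Any interval of length $O_P(n^{-1/2})$ around it then has coverage tending to zero.

\section{A Numerical Illustration}\label{sec:example}

Consider $n$ women and $n$ men with $U_{ij}=s$ and $U_{ji}=-s$, so that $h_e=1$ and $\theta_0=0$. For every $s$, we have $\xi_v=\xi\equiv(\sqrt5-1)/2$ and $I_n=\xi(1-\xi)/(2-\xi)$. Under logit tastes, $\sqrt n\,\widehat\theta_n$ is asymptotically normal with mean $-2\xi\cosh s$. Table \ref{tab} evaluates this limit. Under normal tastes, $(\log n)\widehat\theta_n\to-s^2$ in probability, so the Wald interval has limiting coverage zero for every $s\ne0$.

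\begin{table}[ht]
\caption{Limit law of $\sqrt n\,\widehat\theta_n$ under logit tastes, and limiting coverage of the uncorrected $95\%$ Wald interval.}\label{tab}
\begin{tabular}{cccc}\toprule
Split $s$ & Mean & Standard deviation & Coverage\\\midrule
0 & $-1.24$ & 2.42 & 0.92\\
1 & $-1.91$ & 2.42 & 0.88\\
2 & $-4.65$ & 2.42 & 0.52\\\bottomrule
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:conclusion}

A single large stable matching with logit tastes behaves like a draw from an exponential family, which gives simple standard errors. The parameter of that family differs from the joint surplus by an amount comparable to those standard errors. Inference on the surplus therefore needs a restriction on how it is split, even though its identification does not. For normal tastes we have obtained the leading term, which is a pure bias, but not the fluctuations around it.

\section{Appendix A: Proofs of Main Results}

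Put $\eps\equiv n^{-1/2}$, $L\equiv(\log n)^2$ and $a_{vu}\equiv\exp(U_{vu})$, and let $n$ be large. A function $g$ on matchings is called \emph{$t$-Lipschitz} if $|g(\mu+e)-g(\mu)|\le t$ whenever $\mu+e$ is defined. Passing through $\mu\cap\mu'$ then gives $|g(\mu)-g(\mu')|\le t|\mu\triangle\mu'|$.

Apply the decreasing map $y\mapsto-J\log G(y/\sigma)$ to all utilities. This produces independent \emph{costs} $X_{vu}$ and $X_{v0}$, with smaller costs preferred. The outside cost $X_{v0}$ is standard exponential. Write $\eps F_{vu}$ and $\eps f_{vu}$ for the distribution function and density of $X_{vu}$. Then
\begin{equation}\label{eq:density}
f_{vu}(x)=e^{-\eps x}\,\frac{G'(z-U_{vu}/\sigma)}{G'(z)},\qquad\text{where }G(z)=e^{-\eps x}.
\end{equation}

We treat both taste distributions through one condition. Let $w(x)\equiv1+x^{-1/8}$. The condition is that there are numbers $0<\delta\le\tau$ with $\eps L^2\le\tau\to0$, and functions $r_{vu}$ on $(0,\infty)$ with $|r_{vu}(x)|\le C(1+x+|\log x|)$, such that for $0<x\le2L$,
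\begin{equation}\label{eq:tail}
\Big|\frac{f_{vu}(x)}{a_{vu}}-1-\delta r_{vu}(x)\Big|\le C\tau^2w(x),\qquad\delta|r_{vu}(x)|\le C\tau w(x).
\end{equation}
Within $(0,2L]$, and for $0\le t\le1$, it implies
\begin{equation}\label{eq:F}
|F_{vu}(x)-a_{vu}x|\le C\tau(1+x),\qquad F_{vu}(x+t)-F_{vu}(x)\le Ct^{7/8},
\end{equation}
and the second bound also holds at $x=0$. With $Z$ standard exponential, we define in general
\begin{equation}\label{eq:cgeneral}
c_{uv}\equiv-\E r_{uv}(\xi_uZ)-\E r_{vu}(\xi_vZ),\qquad\lambda_e^*\equiv\lambda_e\exp(-\delta c_e),
\end{equation}
and write $\E^*$ for expectation under $\pi_{\lambda^*}$. For logit tastes, $f_{vu}(x)=a_{vu}\exp(-\eps a_{vu}x)$. Hence \eqref{eq:tail} holds with $\delta=\eps$, $\tau=\eps L^2$ and $r_{vu}(x)=-a_{vu}x$, and \eqref{eq:cgeneral} agrees with Section \ref{sec:main}.

The \emph{threshold} $x_v$ of agent $v$ in a matching $\mu$ is the cost of his or her outcome. Stability means that $X_{v0}>x_v$ for every matched $v$, and that no $uv\notin\mu$ has both $X_{uv}<x_u$ and $X_{vu}<x_v$. The probability that $\mu$ is stable with all thresholds at most $L$ is therefore
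\begin{equation}\label{eq:p}
p(\mu)\equiv\int_{(0,L]^{\mathcal V}}\prod_ve^{-x_v}\prod_{uv\in\mu}\frac{f_{uv}(x_u)f_{vu}(x_v)}n\prod_{uv\notin\mu}\Big(1-\frac{F_{uv}(x_u)F_{vu}(x_v)}n\Big)dx .
\end{equation}
Conditionally on this event, let $Q_\mu$ be the law of the thresholds and $D(\mu)$ the probability that $\mu=\mu^M$. The event $\Omega\equiv\{\max_vX_{v0}\le L\}$ has probability at least $1-Kne^{-L}$, and on it every stable matching has thresholds at most $L$. Thus
\begin{equation}\label{eq:mass}
p(\mu)D(\mu)\le P(\mu^M=\mu),\qquad 1-Kne^{-L}\le\sum_\mu p(\mu)D(\mu)\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:tv}]
By Lemma \ref{l:ratio}, $\log(p/\pi_{\lambda^*})$ is $C\tau^2$-Lipschitz. By Lemma \ref{l:det}(ii), $D=D_0\{1+O(\eps L^3)\}$, where $D_0\ge1/C$ and $\log D_0$ is $C/n$-Lipschitz. We can therefore write
\[
p(\mu)D(\mu)=M_n\,\pi_{\lambda^*}(\mu)\,e^{g(\mu)}\{1+O(\eps L^3)\},
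\]
where $M_n$ does not depend on $\mu$, $g$ is $C\tau^2$-Lipschitz, and $\E^*g=0$. Since $\sqrt n\tau^2=\eps L^4$, Lemma \ref{l:dimer}(ii) gives
\[
\sum_\mu|p(\mu)D(\mu)-M_n\pi_{\lambda^*}(\mu)|\le CM_n\eps L^4 .
\]
Together with \eqref{eq:mass}, this shows first that $M_n=1+O(\eps L^4)$ and then that \eqref{eq:tv} holds.

Since $D\ge1/C$, \eqref{eq:mass} also gives $\sum_\mu p(\mu)\le C$. This bounds the expected number of stable matchings on $\Omega$. By Lemma \ref{l:rotation}, a woman whose outcome varies lies on a cycle of some stable matching. By Lemma \ref{l:det}(i), the expected number of such women is at most $CL^4\sum_\mu p(\mu)+KnP(\Omega^c)\le CL^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:clt}]
By Theorem \ref{t:tv}, $|\obs\triangle\mu^M|=O_P(L^4)$, and the law of $\mu^M$ may be replaced by $\pi_{\lambda^*}$. By the Cram\'er--Wold device, we may take $k$ scalar. Let $T\equiv\eps\sum_ek_e(\mu_e-m_e)$. Tilting $\pi_{\lambda^*}$ by $e^{tT}$ gives the monomer--dimer law with weights $\lambda_e\exp\{\eps(tk_e-c_e)\}$. Lemmas \ref{l:dimer}(iii) and \ref{l:fixed}(iii), together with $\sum_em_e\le Kn$, give
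\[
\frac d{dt}\log\E^*e^{tT}=\eps\Big\{\sum_ek_em_e\,\eps(t\bar k_e-\bar c_e)+O(1)\Big\}=t\langle k,k\rangle-\langle k,c\rangle+O(\eps),
\]
uniformly for bounded $t$. Hence $\log\E^*e^{tT}=t^2\langle k,k\rangle/2-t\langle k,c\rangle+O(\eps)$ for each $t$. Convergence of moment generating functions completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:normal}]
By Lemma \ref{l:fixed}(iii), the map $\theta\mapsto n^{-1}\sum_eh_em_e(\theta)$ has Jacobian $I_n(\theta)$, and its second derivatives are bounded on bounded sets. On such sets, $m_e\ge1/(Cn)$ and $\xi_v\ge1/C$. For scalar $k$, the inequality $k_{uv}^2\le3(\bar k_{uv}^2+\nu_u^2+\nu_v^2)$ then gives $n^{-2}\sum_ek_e^2\le C\langle k,k\rangle$. By Assumption \ref{a:surplus}, the eigenvalues of $I_n(\theta)$ lie in $[1/C,C]$.

The map is thus the gradient of a strictly convex function that is strongly convex near $\theta_0$, uniformly in $n$. Put $\Delta_n\equiv n^{-1}\sum_eh_e(\obs_e-m_e)$. Once $\|\Delta_n\|$ is below a fixed constant, $\widehat\theta_n$ exists, is unique, and satisfies
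\begin{equation}\label{eq:linear}
\widehat\theta_n-\theta_0=I_n^{-1}\Delta_n+O(\|\Delta_n\|^2).
\end{equation}
Corollary \ref{c:clt} now gives \eqref{eq:normal}.

For general $k$, divide \eqref{eq:ee} by $n$. Its derivative at $\theta_0$ is $-\Gamma_n+O_P(\eps)$, by Corollary \ref{c:clt} applied to $\partial k/\partial\theta$. Its second derivatives are bounded, because $\sum_e(\obs_e+m_e(\theta))\le Kn$. Taylor expansion and consistency yield
\[
\sqrt n(\widetilde\theta_n-\theta_0)=\Gamma_n^{-1}\eps\sum_ek_e(\obs_e-m_e)+o_P(1),
\]
and Corollary \ref{c:clt} applies again. The variance comparison is the Cauchy--Schwarz inequality for \eqref{eq:inner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:impossible}]
As $s$ ranges over $[-\kappa,\kappa]$, $c_e(\theta_0,s)$ covers $[c_e^-,c_e^+]$. The length of this interval is at least
\[
\tfrac12\{c_e(\theta_0,\kappa)+c_e(\theta_0,-\kappa)\}-c_e(\theta_0,0)=(\cosh\kappa-1)\,c_e(\theta_0,0).
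\]
Here $c_e(\theta_0,0)$ is bounded below in terms of $K$. For a suitable $\rho$, the length therefore exceeds $|h_e^\top t|$, and we can choose $s_e,s_e'\in[-\kappa,\kappa]$ with
\[
c_e(\theta_0,s'_e)-c_e(\theta_0,s_e)=h_e^\top t .
\]
Take the markets $(\theta_0,s)$ and $(\theta_0+\eps t,s')$. Both satisfy Assumption \ref{a:market} with a larger constant. The logarithms of their weights $\lambda^*_e$ differ by
\[
\eps h_e^\top t-\eps c_e(\theta_0+\eps t,s'_e)+\eps c_e(\theta_0,s_e)=O(\eps^2),
\]
by Lemma \ref{l:fixed}(iii). Lemma \ref{l:dimer}(ii) shows that the two monomer--dimer laws are within $O(\eps)$ in total variation, and Theorem \ref{t:tv} transfers the closeness to $\mu^M$.

For (i), the limit laws of $\sqrt n(\widetilde\theta_n-\theta_0)$ would coincide along the two sequences, yet have means $0$ and $t$. For (ii), along either sequence the interval contains both $\ell^\top\theta_0$ and $\ell^\top\theta_0+\eps\ell^\top t$ with probability at least $1-2\alpha-o(1)$.
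\end{proof}

\begin{proof}[Proof of Theorem \ref{t:coverage}]
By Lemma \ref{l:fixed}(iii), $n^2\omega_e$, $c_e^\pm$ and $I_n^{-1}$ are bounded and Lipschitz in $\theta$ near $\theta_0$, uniformly in $e$ and $n$. Hence $\widehat b-b$ and $\widehat q-q$ are $o_P(1)$. Since $\ell^\top I_n^{-1}\langle h,c\rangle=\sum_e\omega_ec_e$, \eqref{eq:normal} gives
\[
\sqrt n\,\ell^\top(\widehat\theta_n-\theta_0)+\widehat b\approx\mathbb N\Big(b-\sum_e\omega_ec_e,\ \ell^\top I_n^{-1}\ell\Big).
\]
The mean is at most $B$ in absolute value. The normal probability of $[-q,q]$ decreases in the absolute mean, so it is at least $1-\alpha$. Equality holds if $c_e=c_e^+$ when $\omega_e\ge0$ and $c_e=c_e^-$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:probit}]
We first verify \eqref{eq:tail} with $\delta=\sigma^{-2}$, $\tau=\delta L^{1/8}$ and
\[
r_{vu}(x)=-U_{vu}(1+\log x)-U_{vu}^2/2 .
\]
Let $S(z)\equiv-\log(1-\Phi(z))$, so that $\sigma=S'(z_n)$. Standard properties of the Mills ratio give $S'(z)\ge z$, $0<S''<1$, $\sigma=z_n+1/z_n+O(z_n^{-3})$ and $z_n^2=\log n+O(\log\log n)$. In particular, $z_n/\sigma=1-\delta+O(\delta^2)$.

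For $x\le2L$, the point $z$ in \eqref{eq:density} satisfies $z\ge z_n/2$ and $S(z)-S(z_n)=-\log x+O(\eps L)$. The mean value theorem gives $|z-z_n|\le C(1+|\log x|)/\sigma$. Taylor's formula then gives $\sigma(z-z_n)=-\log x+O(\delta(1+\log^2x))$. Therefore
\[
\log\frac{f_{vu}(x)}{a_{vu}}=U_{vu}\Big(\frac z\sigma-1\Big)-\frac{\delta U_{vu}^2}2-\eps x=\delta r_{vu}(x)+O\big(\delta^2(1+\log^2x)\big),
\]
and this logarithm is at most $C\delta(1+|\log x|)$ in absolute value. Exponentiating,
\[
|f_{vu}(x)/a_{vu}-1-\delta r_{vu}(x)|\le C\delta^2(x^{1/8}+x^{-1/8})\le C\tau^2w(x).
\]
The second bound in \eqref{eq:tail} is immediate. As $\E\log Z=-\gamma$, the array \eqref{eq:cgeneral} equals $c^N$.

Lemma \ref{l:det}(i) and \eqref{eq:mass} give $\sum_\mu p(\mu)\le\exp(CL^4)$. The function $g\equiv\log(p/\pi_{\lambda^*})$ is $C\tau^2$-Lipschitz by Lemma \ref{l:ratio}, and $\E^*g\le CL^4$ by Jensen's inequality. Take scalar $|k_e|\le1$, and put $T\equiv\sum_ek_e(\mu_e-\E^*\mu_e)$. Applying Lemma \ref{l:dimer}(i) to $g\pm\tau^2T$ yields
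\[
\sum_{\mu:\,|T|>Mn\tau^2}p(\mu)\le2\exp(CL^4+Cn\tau^4-Mn\tau^4),
\]
which tends to zero for a large constant $M$. Since $P(\Omega)\to1$, every stable matching has $|T|\le Mn\tau^2$ with probability approaching one. Lemmas \ref{l:dimer}(iii) and \ref{l:fixed}(iii) give
\[
\frac1n\sum_ek_e(\E^*\mu_e-m_e)=-\delta\langle k,c^N\rangle+O(\delta^2).
\]
The first claim follows, because $\delta\log n=1+O(\log\log n/\log n)$ and $\tau^2\log n=O((\log n)^{-1/2})$. The second follows from \eqref{eq:linear}, which does not involve the taste distribution.
\end{proof}

\section{Appendix B: Proofs of Technical Lemmas}

The first two lemmas concern arbitrary weights $0<\lambda_e\le C/n$. Put $\Lambda\equiv\max_v\sum_u\lambda_{uv}$, which is bounded. Lemmas \ref{l:thresholds}, \ref{l:ratio} and \ref{l:det} hold under Assumption \ref{a:market} and \eqref{eq:tail}, uniformly over all matchings.

\begin{lemma}\label{l:fixed}
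(i) The system \eqref{eq:fixed} has a unique positive solution, and $1/(1+\Lambda)\le\xi_v\le1$.

(ii) If $H_v\ge0$ and $|H_v-\sum_u\lambda_{uv}/(1+H_u)|\le t$ for all $v$, then $|1/(1+H_v)-\xi_v|\le(1+\Lambda)t$ for all $v$.

(iii) The map $\log\lambda\mapsto\log\xi$ has bounded derivatives of each order in the supremum norm. Its first derivative in direction $k$ is $-\nu(k)$. In particular, for $\|k\|_\infty\le C$,
\[
m_e(\lambda e^k)=m_e(\lambda)\{1+\bar k_e+O(\|k\|_\infty^2)\}.
\]
\end{lemma}

\begin{proof}
The vector $y=-\log\xi$ must be a fixed point of $\Psi_v(y)\equiv\log(1+\sum_u\lambda_{uv}e^{-y_u})$ on $[0,\infty)^{\mathcal V}$. The absolute row sums of the Jacobian of $\Psi$ are at most $\Lambda/(1+\Lambda)$. So $\Psi$ is a contraction, which proves (i). In (ii), the vector $y=\log(1+H)$ has $\|y-\Psi(y)\|_\infty\le t$, and is thus within $(1+\Lambda)t$ of the fixed point.

For (iii), the derivatives of $\Psi$ in $(\log\lambda,y)$ are bounded in the supremum norm, and $(\Id-\partial_y\Psi)^{-1}$ has norm at most $1+\Lambda$. The bounds follow by implicit differentiation. The first derivative $\nu$ of $y$ solves $\nu_v=\sum_um_{uv}(k_{uv}-\nu_u)$. Since $\sum_um_{uv}=1-\xi_v$, these are the normal equations for $\nu(k)$.
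\end{proof}

\begin{lemma}\label{l:dimer}
Let $\mu\sim\pi_\lambda$, and let $g$ be $t$-Lipschitz. Then:

(i) $\E\exp(g-\E g)\le\exp(Cnt^2)$.

(ii) If $nt^2\le1$, then $\E|\exp(g-\E g)-1|\le C\sqrt n\,t$.

(iii) $\sum_e|\E\mu_e-m_e|\le C$.
\end{lemma}

\begin{proof}
For $S\subset\mathcal V$, let $\pi_S$ be the monomer--dimer law on $S$. Let $\Delta$ be the maximum, over $S$ and $v\in S$, of the Wasserstein distance between $\pi_S$ and $\pi_{S-v}$ for the metric $|\mu\triangle\mu'|$. Under $\pi_S$, agent $v$ is single with probability at least $1/(1+\Lambda)$, and the matching then has law $\pi_{S-v}$. If $v$ is matched to $u$, the rest has law $\pi_{S-v-u}$, which is within $\Delta$ of $\pi_{S-v}$. Hence $\Delta\le(1+\Delta)\Lambda/(1+\Lambda)$, that is, $\Delta\le\Lambda$.

Reveal the women's outcomes one at a time. At each step, the unrevealed part has a law $\pi_S$. By the preceding bound, the Doob martingale of $g$ has increments at most $2(1+\Lambda)t$ in absolute value. Hoeffding's lemma gives (i). For $Y=g-\E g$, we have $\E(e^Y-1)^2\le\E e^{2Y}-1$, which gives (ii).

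For (iii), let $\zeta_u$ and $\zeta_u^{v}$ be the probabilities that $u$ is single under $\pi_{\mathcal V}$ and $\pi_{\mathcal V-v}$. Then
\[
\E\mu_{uv}=\lambda_{uv}\zeta_v\zeta_u^v,\qquad\sum_u|\zeta_u^v-\zeta_u|\le2\Lambda .
\]
It follows that $1/\zeta_v-1=\sum_u\lambda_{uv}\zeta_u+O(1/n)$. Lemma \ref{l:fixed}(ii) gives $\zeta_v=\xi_v+O(1/n)$. Thus $\sum_u|\E\mu_{uv}-m_{uv}|\le C/n$ for each $v$, and we sum over $v$.
\end{proof}

\begin{lemma}\label{l:thresholds}
Let $x\sim Q_\mu$.

(i) For deterministic coefficients with $|\beta_v|\le C/n$, we have $\sum_v\beta_v(x_v-\xi_v)=O(\tau)$ with probability $1-O(n^{-10})$.

(ii) If $v$ is single in $\mu$, then $\E w(x_v)^2\le C$. If also $|\psi|\le w$ on $(0,L]$, then
\[
\E\psi(x_v)=\E[\psi(\xi_vZ);\ \xi_vZ\le L]+O(\tau).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:p}, the thresholds on one side are independent given those on the other. The conditional density of $x_v$ on $(0,L]$ is proportional to
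\[
e^{-x}\varphi_v(x)\Pi_v(x),\qquad\Pi_v(x)\equiv\prod_{u\ne\mu(v)}\Big(1-\frac{F_{vu}(x)F_{uv}(x_u)}n\Big),
\]
where $\varphi_v=f_{v\mu(v)}/a_{v\mu(v)}$ if $v$ is matched, and $\varphi_v=1$ otherwise. In both cases, $|\varphi_v-1|\le C\tau w$. Since $x_v\le L$ and $\tau\ge\eps L^2$, Hoeffding's inequality shows that a sum $\sum_v\beta_vx_v$ over one side is within $\tau$ of its conditional mean, except with probability $2\exp(-L^2/C)$. We use this bound $O(n)$ times, so the exceptional events have total probability $O(n^{-10})$.

The function $\Pi_v$ is decreasing. Hence the conditional mean of $x_v$ is at most the mean of the density proportional to $e^{-x}\varphi_v(x)$, which is at most $2$. Outside an exceptional event, the thresholds on each side therefore sum to at most $Cn$.

Suppose that this holds on the side opposite to $v$, and let $H_v\equiv\sum_u\lambda_{uv}x_u\le C$. By \eqref{eq:F}, $-\log\Pi_v(x)=xH_v+O(\tau(1+x))$. Both $-\log\Pi_v(x)$ and $xH_v$ are nonnegative, so $|\Pi_v(x)-e^{-xH_v}|\le C\tau(1+x)$. After normalization, the conditional density of $x_v$ is
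\begin{equation}\label{eq:cond}
(1+H_v)e^{-(1+H_v)x}+O\big(\tau(1+x)w(x)e^{-x}\big),
\end{equation}
and its mean is $1/(1+H_v)+O(\tau)$. Apply Hoeffding's inequality with $\beta_v=\lambda_{uv}$ for every $u$. Outside an exceptional event,
\[
H_u=\sum_v\frac{\lambda_{uv}}{1+H_v}+O(\tau)\qquad\text{for all }u\in\mathcal V .
\]
Lemma \ref{l:fixed}(ii) gives $1/(1+H_v)=\xi_v+O(\tau)$ for all $v$. One more application of Hoeffding's inequality on each side proves (i).

For (ii), consider the event that the thresholds opposite to $v$ sum to at most $Cn$ and that $|1/(1+H_v)-\xi_v|\le C\tau$. It depends only on the opposite side, and on it both claims follow from \eqref{eq:cond}. Off this event, \eqref{eq:F} still gives $\Pi_v(x)\ge1-CLx^{7/8}\ge1/2$ for $x\le L^{-2}$. The conditional density is thus always at most $CL^2e^{-x}$, and the complement contributes $O(L^2n^{-10})$.
\end{proof}

\begin{lemma}\label{l:ratio}
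$\log\{p(\mu+e)/p(\mu)\}=\log\lambda_e^*+O(\tau^2)$.
\end{lemma}

\begin{proof}
Let $e=uv$, and put $Y_u\equiv f_{uv}(x_u)/a_{uv}-1$ and $Y_v\equiv f_{vu}(x_v)/a_{vu}-1$. By \eqref{eq:p},
\[
\frac{p(\mu+e)}{p(\mu)}=\lambda_e\,\E_{Q_\mu}\left[\frac{(1+Y_u)(1+Y_v)}{1-F_{uv}(x_u)F_{vu}(x_v)/n}\right].
\]
The denominator is $1+O(L^2/n)=1+O(\tau^2)$. By \eqref{eq:tail}, Lemma \ref{l:thresholds}(ii) and the Cauchy--Schwarz inequality, $\E|Y_uY_v|\le C\tau^2$. The same lemma with $\psi=\delta r_{uv}/(C\tau)$ gives $\E Y_u=\delta\E r_{uv}(\xi_uZ)+O(\tau^2)$, since the range $\xi_uZ>L$ contributes $O(Le^{-L})$. The same holds for $Y_v$. The ratio is therefore $\lambda_e\{1-\delta c_e+O(\tau^2)\}$, and $\delta\le\tau$.
\end{proof}

The last two lemmas deal with selection. Let $\mu$ be stable. A man $j\ne\mu(i)$ is \emph{available} to a matched woman $i$ if he prefers her to his outcome in $\mu$. Let $\mathrm{next}(i)$ be her favorite among the available men and her outside option. Draw an arrow $i\to i'$ if $\mathrm{next}(i)=\mu(i')$. The directed cycles of this graph are called the \emph{cycles of $\mu$}; they are the rotations of \citet{irving}. The following lemma is standard, and we include the proof to cover outside options. It uses two classical facts: every man weakly prefers $\mu^M$ to any stable matching \citep{gale}, and the same agents are single in all stable matchings \citep{mcvitie}.

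\begin{lemma}\label{l:rotation}
A stable matching equals $\mu^M$ if and only if it has no cycle. A woman whose outcome differs between two stable matchings lies on a cycle of some stable matching.
\end{lemma}

\begin{proof}
Given a cycle of $\mu$, assign each woman $i$ on it to $\mathrm{next}(i)$. The new matching is individually rational. It is weakly better for all men and strictly better for some. If $(i,j)$ blocked it, then $j$ would prefer $i$ to his outcome in $\mu$. If $i$ is off the cycle, this contradicts the stability of $\mu$. If she is on it, this contradicts the definition of $\mathrm{next}(i)$. So the new matching is stable, and $\mu\ne\mu^M$.

Conversely, let $\mu\ne\mu^M$, and let $S$ be the set of women whose partners differ. For $i\in S$, the man $\mu^M(i)$ is available and better than her outside option. Hence $j=\mathrm{next}(i)$ is a man whom she likes at least as much as $\mu^M(i)$. The outcome of $j$ differs between $\mu$ and $\mu^M$. This is clear if $j=\mu^M(i)$, and otherwise it holds because $(i,j)$ does not block $\mu^M$. Thus $\mu(j)\in S$. The arrows map $S$ into itself, so there is a cycle.

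Repeated reassignment along cycles therefore leads from any stable matching to $\mu^M$. Each step changes the outcomes of only the women on the cycle, which proves the last claim.
\end{proof}

Now condition on the stability of $\mu$ and on its thresholds $x\in(0,L]^{\mathcal V}$. The pairs $(X_{ij},X_{ji})$ with $ij\notin\mu$ and the outside costs remain independent, because each restriction involves only one of them. The arrow of woman $i$ depends only on $X_{i0}$ and the pairs that contain $i$. The arrows are thus independent. Let $\mathsf P_{ii'}$ be the probability of $i\to i'$. Inclusion--exclusion writes the probability of no cycle as a sum over collections of disjoint cycles, with a factor $-1$ for each cycle. This is the Leibniz expansion of $\det(\Id-\mathsf P)$. By Lemma \ref{l:rotation},
\begin{equation}\label{eq:det}
D(\mu)=\E_{Q_\mu}\det(\Id-\mathsf P).
\end{equation}

\begin{lemma}\label{l:det}
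(i) $D(\mu)\ge\exp(-CL^4)$, and the conditional expected number of women on cycles of $\mu$ is at most $CL^4$.

(ii) Under logit tastes, $D=D_0\{1+O(\eps L^3)\}$, where $1/C\le D_0\le1$ and $\log D_0$ is $C/n$-Lipschitz.
\end{lemma}

\begin{proof}
(i) The event $\mathrm{next}(i)=j$ requires either $X_{i0}>2L$, or both $X_{ji}<L$ and $X_{ij}\le2L$. Since $X_{i0}-x_i$ is standard exponential, the entries of $\mathsf P$ are at most $e^{-L}+CL^2/n\le CL^2/n$.

An available man has $X_{ij}>x_i$. By \eqref{eq:F}, the probability that some available man has $X_{ij}\le x_i+L^{-2}$ is at most $CL\cdot L^{-7/4}\le1/2$. Independently, $X_{i0}\le x_i+L^{-2}$ with probability at least $L^{-2}/2$. So the row sums of $\mathsf P$ are at most $1-L^{-2}/4$, and
\[
\sum_{l\ge1}\tr\mathsf P^l\le CL^2\sum_{l\ge1}(1-L^{-2}/4)^{l-1}\le CL^4 .
\]
This sum bounds both $-\log\det(\Id-\mathsf P)=\sum_ll^{-1}\tr\mathsf P^l$ and the expected number of women on cycles.

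(ii) For matched women $i\ne i'$, let $A_{ii'}\equiv\xi_i\lambda_{i\mu(i')}$, and let $A_{ii}\equiv0$. Put
\[
\mathsf P_0\equiv A\diag(\xi_{\mu(i)}),\qquad\mathsf P_1\equiv A\diag(x_{\mu(i)}),\qquad D_0(\mu)\equiv\det(\Id-\mathsf P_0).
\]
The entries of $\mathsf P_0$ are at most $C/n$, and its row sums are at most $1-\xi_i\le1-1/C$. The trace series gives $1/C\le D_0\le1$. Adding a pair to $\mu$ appends a row $y^\top$ and a column $z$ to $\mathsf P_0$, with a zero diagonal entry. This multiplies $D_0$ by $1-y^\top(\Id-\mathsf P_0)^{-1}z=1+O(1/n)$.

It remains to compare $D$ with $D_0$. By Lemma \ref{l:thresholds}(i) and a union bound, the following hold for all $i,i''$ with $Q_\mu$-probability $1-O(n^{-8})$:
\begin{equation}\label{eq:good}
\sum_j\lambda_{ij}x_j=\frac1{\xi_i}-1+O(\tau),\qquad
\sum_{i'}A_{ii'}A_{i'i''}(x_{\mu(i')}-\xi_{\mu(i')})=O(\tau/n).
\end{equation}
Fix such an $x$. The men $j\ne\mu(i)$ are available to $i$ independently, with probabilities $q_j=\eps a_{ji}x_j\{1+O(\eps L)\}$. Given availability, $X_{ij}-x_i$ is exponential with rate $\eps a_{ij}$. Therefore
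\[
P\{\mathrm{next}(i)=j\}=q_j\,\E\frac{\eps a_{ij}}{1+\eps a_{ij}+Y},
\]
where $Y$ is the sum of $\eps a_{ij'}$ over the other available men $j'$. By \eqref{eq:good}, $Y$ has mean $1/\xi_i-1+O(\tau)$ and variance $O(\eps)$. A second-order Taylor expansion shows that the probability is $\xi_i\lambda_{ij}x_j\{1+O(\tau)\}$. Hence the entries of $\mathsf P-\mathsf P_1$ are $O(\tau L/n)$.

The matrices $\mathsf P$, $\mathsf P_0$ and $\mathsf P_1$ lie in the convex set of nonnegative matrices with entries at most $CL/n$ and row sums at most $1-1/C$. For $\mathsf Q$ in this set, $R=(\Id-\mathsf Q)^{-1}$ is nonnegative with bounded row sums. The derivative of $\log\det(\Id-\mathsf Q)$ in a direction $N$ is $-\tr(RN)$, and
\begin{equation}\label{eq:trace}
|\tr(RN)|\le Cn\max_{i,i'}|N_{ii'}| .
\end{equation}
Replacing $\mathsf P$ by $\mathsf P_1$ thus changes the log determinant by $O(\tau L)$.

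Next let $N=\mathsf P_1-\mathsf P_0$, and let $\mathsf Q$ lie on the segment between $\mathsf P_0$ and $\mathsf P_1$. As $\tr N=0$ and $R=\Id+\mathsf QR$, we have $\tr(RN)=\tr(RN\mathsf Q)$. Each entry of $N\mathsf Q$ is the second sum in \eqref{eq:good} times a number in $(0,L]$. By \eqref{eq:trace}, replacing $\mathsf P_1$ by $\mathsf P_0$ also changes the log determinant by $O(\tau L)$.

We conclude that $\det(\Id-\mathsf P)=D_0\{1+O(\eps L^3)\}$ on the event \eqref{eq:good}. The determinant is a probability, so the complement contributes $O(n^{-8})$ to \eqref{eq:det}.
\end{proof}

\end{document}
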